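# Steady Navier–Stokes flows in plane exterior domains: arbitrary flux, and zero velocity at infinity under a single symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary Navier–Stokes system in a plane exterior Lipschitz domain has a solution with finite Dirichlet integral for every boundary datum, with no restriction on the fluxes. If the data are invariant under one reflection or one nontrivial rotation, the solution tends to zero at infinity. No smallness is assumed, and the net force need not vanish. In particular, outside a symmetric obstacle there is a flow that equals a nonzero constant on the boundary and vanishes at infinity.

## 1. Introduction

Let $\Omega=\mathbb R^2\setminus\bigcup_{j=1}^N\overline{O_j}$, where the $O_j$ are bounded simply connected Lipschitz domains with disjoint closures. Put $\Gamma_j=\partial O_j$. We consider

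$$-\Delta u+u\cdot\nabla u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=a\ \text{ on }\partial\Omega, \tag{1.1}$$

$$u(x)\to0\quad\text{uniformly as }|x|\to\infty. \tag{1.2}$$

Throughout, $a\in H^{1/2}(\partial\Omega)^2$, and $f\in L^2(\Omega)^2$ has bounded support. A *D-solution* is a weak solution $u\in H^1_{\rm loc}(\overline\Omega)^2$ of (1.1) with $\nabla u\in L^2(\Omega)$. With $\mathbf n$ the outer normal of $\Omega$, the fluxes are

$$F_j=-\int_{\Gamma_j}a\cdot\mathbf n,\qquad F=\sum_jF_j .$$

### Previous results

**The exterior flux problem.** Does a D-solution always exist?

- Leray [L] proved this when all $F_j=0$, and A. Russo [R] when $\sum|F_j|<2\pi$.
- Korobkov, Pileckas and Russo treated reflection-symmetric data [KPR14], and general data with $F=0$ [KPR20]. The latter paper lists arbitrary fluxes as an open problem.
- For large $F$ without symmetry, the known results concern small perturbations of explicit flows outside a disc: Higaki [H], Guo–Hillairet [GH] and Li–Pan [LP].

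The corresponding problem in bounded domains was solved in [KPR15], and for Lipschitz boundaries in [Z].

**Zero velocity at infinity.** Can (1.2) be achieved? For general data this is open even when the data are small.

- It is known under symmetries that force the circular means of $u$ to vanish, such as two perpendicular reflections [G, PR].
- It is known near explicit flows outside a disc [HW, H, GH, LP].
- In the whole plane, Guillod, Korobkov and Ren [GKR] proved it when $\int f=0$.

A single reflection allows a nonzero net force. In that regime Guillod and Wittwer [GuW] predicted a slowly decaying jet. It is noted in [KPR20] that the existence of a solution which is constant on $\partial\Omega$ and zero at infinity is unknown, even for small data. For the Stokes system there is no such solution; this is the Stokes paradox.

### New results

Put $K=1+\|a\|_{H^{1/2}}+\|f\|_{L^2}$ and $\mathcal F=2+\sum_j|F_j|$.

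**Theorem A.** *Let $N\ge1$. For all $a$ and $f$, problem (1.1) has a D-solution with*
$$\|\nabla u\|_{L^2(\Omega)}\le\exp\big(K\mathcal F^{C\mathcal F}\big).$$
*Here $C$ depends only on $\Omega$ and on a disc containing $\operatorname{supp}f$.*

**Theorem B.** *Let $N\ge0$, so that $\Omega=\mathbb R^2$ is allowed. Suppose that some $S\in O(2)\setminus\{I\}$ satisfies $S\Omega=\Omega$, $a\circ S=Sa$ and $f\circ S=Sf$. Then (1.1)–(1.2) has a D-solution with $u\circ S=Su$.*

The main case of Theorem B is that of a reflection. It gives, for example, flows vanishing at infinity

- outside any obstacle symmetric about the $x_1$-axis, with $f=0$ and $u=\lambda e_1$ on the boundary, for every $\lambda\in\mathbb R$;
- in $\mathbb R^2$, for every compactly supported $L^2$ force of the form $f_1(|x|)e_1$.

We do not identify the limit at infinity for data with no symmetry, and we prove no decay rate.

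### Method

Higaki [H] does not treat a large flux as a perturbation. He keeps it as a drift in the vorticity equation, obtains decay of the vorticity from that drift, and recovers the velocity by the Biot–Savart law. Away from the force, his zero Fourier mode carries no vorticity flux across circles. He also fixes the circulation at infinity, which removes Hamel's unbounded family of solutions.

Following him, we fix the circulation. On a large circle we impose zero tangential velocity and constant Bernoulli pressure, a boundary condition of the type studied in [CMP]. It gives zero circulation and zero vorticity flux. Lemma 1, which resembles his zero-mode computation, then leads to Theorem A.

For Theorem B a hypothetical nonzero limit velocity acts as a drift. It forces the far vorticity in a half-plane to have essentially one sign, and the Biot–Savart law then gives a contradiction.

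Several other ideas are borrowed. Energy estimates between level sets of the Bernoulli pressure come from [KPR15], and Lipschitz collars are used for this purpose in [Z]. That the vorticity keeps its sign between such level sets goes back to [A, KPR21]. The slicing in Lemma 5 adapts Carleman's method for nodal domains.

### Notation and quoted results

We write $C_r=\partial B_r$, $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $y^\pm=\max(\pm y,0)$. The vorticity is $\omega=\operatorname{rot}u=\partial_1u_2-\partial_2u_1$, and $\Phi=p+|u|^2/2$. A bar denotes the mean over a circle.

Let $u$ solve the unforced system in an annulus with radii $r_1<r_2$, and let $d$ be the $L^2$ norm of $\nabla u$ there. Gilbarg and Weinberger [GW] proved

$$|\bar p(r_1)-\bar p(r_2)|\le d^2/(2\pi). \tag{1.3}$$

The first basic estimate of [GKR] states that $|\bar u(r_1)-\bar u(r_2)|\le C(1+(r_1m)^{-1})d$, where $m=\max_i|\bar u(r_i)|$ and $C$ is universal. The left side is also at most $2m$. Hence

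$$|\bar u(r_1)-\bar u(r_2)|\le C(d+\sqrt d)\qquad\text{if }r_1\ge1. \tag{1.4}$$

Finally, every D-solution converges uniformly to a constant vector at infinity [KPR19].

## 2. The truncated problem

After a dilation, the obstacles and $\operatorname{supp}f$ lie in $B_{1/2}$. Put $\Omega_r=\Omega\cap B_r$. Fix a solenoidal extension $A$ of $a$ with

$$A=\frac F{2\pi}\frac x{|x|^2}\ \text{ for }|x|\ge1,\qquad \|A\|_{H^1(\Omega_1)}\le CK .$$

If $N=0$, take $A=0$. For $R\ge10$ let

$$\mathcal W=\{\varphi\in H^1(\Omega_R)^2:\ \varphi=0\text{ on }\partial\Omega,\ \varphi_\theta=0\text{ on }C_R\},$$

and let $\mathcal V$ be its solenoidal subspace. Integrating $(\operatorname{rot}v)^2=|\nabla v|^2+2\det\nabla v$ gives

$$\|\operatorname{rot}v\|_2^2=\|\nabla v\|_2^2+\int_0^{2\pi}v_r(R,\theta)^2\,d\theta\qquad(v\in\mathcal V). \tag{2.1}$$

An *$R$-solution* is a pair $u=A+v$, $v\in\mathcal V$, and $\Phi\in L^2(\Omega_R)$ such that

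$$\int\big(\omega\operatorname{rot}\varphi+\omega u^\perp\cdot\varphi-f\cdot\varphi\big)=\int\Phi\operatorname{div}\varphi\qquad(\varphi\in\mathcal W). \tag{2.2}$$

Since $\operatorname{div}:\mathcal W\to L^2$ is onto, $\Phi$ exists as soon as the left side vanishes on $\mathcal V$.

Put $g=\omega+i\Phi$ and identify vectors with complex numbers. Then (2.2) gives the momentum equation in the equivalent forms

$$\nabla\Phi=\nabla^\perp\omega-\omega u^\perp+f,\qquad 2\bar\partial g=\omega u+if. \tag{2.3}$$

**Regularity.** Initially $\omega u\in L^q$ for all $q<2$. Two applications of interior regularity for $\bar\partial$ give $g\in H^1_{\rm loc}$, so $u\in H^2_{\rm loc}$. Both are smooth for $1/2<|x|<R$.

Near $C_R$ use the conformal coordinates $(\log r,\theta)$, and extend $\omega$ evenly and $\Phi$ oddly. Since $\varphi_r$ is unrestricted on $C_R$, (2.2) shows that $\bar\partial g\in L^q$ across $C_R$. The same bootstrap gives $g\in W^{1,q}$ there for all $q<\infty$. Thus $g$ is Hölder continuous up to $C_R$, and

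$$\Phi=0,\quad u_\theta=0\qquad\text{on }C_R .$$

A local stream function solves a Neumann problem, so $u$ is $C^1$ up to $C_R$.

**Lemma 1.** *Consider an $R$-solution, and let $1\le r<R$.*

(a) *If $r<s<R$ and $\omega$ has no zero on $C_r\cup C_s$, then it has no zero between these circles.*

(b) *If $r<|x|<R$ and $\Phi(x)\notin\Phi(C_r)$, then $\omega(x)\ne0$.*

(c) $\max_{C_r}\Phi\ge0$.

*Proof.* For real $c$, (2.3) gives $|\bar\partial(g-ic)|\le|u|\,|g-ic|$. By the Bers–Vekua similarity principle, $g-ic=e^\tau h$ with $\tau$ continuous on $\mathbb C$ and $h$ holomorphic in the annulus. So the argument principle applies to $g-ic$.

(a) On both circles $g-ic$ omits the imaginary axis, so its winding numbers vanish. Thus $g\neq ic$ in between, for every real $c$.

(b) If $c\notin\Phi(C_r)\cup\{0\}$, then $g-ic$ omits the real axis on $C_r\cup C_R$, and so has no zero. If $0\notin\Phi(C_r)$, an interior zero of $g$ would be isolated and of positive index. It would persist for $g-ic$ with small $c\ne0$, which we have just excluded.

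(c) Suppose $m=\max_{C_r}\Phi<0$. Let $G$ be the component of $\{r<|x|<R,\ \Phi>m\}$ adjacent to $C_R$. By (b), $\omega$ has a strict sign in $G$.

Take a smooth nondecreasing $\phi$ equal to $0$ near $m$ and to $1$ near $[0,\infty)$. Put $\chi=\phi(\Phi)1_G$. Then $\nabla\chi$ has compact support in $G$, and the circulation on $C_R$ is zero. In $G$ we have $-u^\perp=\nabla\Phi/\omega-\nabla^\perp\log|\omega|$. Therefore

$$0=\int\operatorname{rot}(\chi u)=\int_G\big(\chi\omega-u^\perp\cdot\nabla\chi\big)=\int_G\Big(\chi\omega+\frac{\phi'(\Phi)|\nabla\Phi|^2}{\omega}\Big).$$

The last integral is nonzero, a contradiction. ∎

## 3. The uniform bound and Theorem A

**Proposition 2.** *If $N\ge1$, every $R$-solution satisfies $J:=\|\omega\|_{L^2(\Omega_R)}\le\exp(K\mathcal F^{C\mathcal F})$, with $C$ independent of $R$.*

We may assume $J\ge K$. Then $\|\nabla u\|_2+\|\nabla v\|_2\le CJ$ by (2.1). Put $H=\Phi/J^2$.

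Moving along a smooth transversal field gives disjoint bi-Lipschitz collars $\Gamma_j\times[0,1]\to\overline\Omega\cap B_1$. Let $s$ be the second coordinate, with level curves $\Gamma_j^s$ and $\Gamma_j^0=\Gamma_j$.

**Lemma 3.** *There is $C_1$ such that, if $0<\varepsilon<1$ and $J\ge e^{C_1K/\varepsilon}$, there are numbers $h_j$ and $s_j\in(0,1)$ with $|H-h_j|\le\varepsilon$ on $\Gamma_j^{s_j}$ and with the following property.*

*Let $\phi:\mathbb R\to[0,1]$ be Lipschitz, nondecreasing, and constant on each $[h_j-\varepsilon,h_j+\varepsilon]$. Define $\chi_\phi\in H^1(\Omega_R)$ as $\phi(h_j)$ in the $j$-th collar $\{s<s_j\}$, and as $\phi(H)$ in the rest $\Omega'$ of $\Omega_R$. Then*

$$\frac1{J^2}\int\chi_\phi\,\omega^2+\frac12\int_{\Omega'}\phi'(H)|\nabla H|^2\le\sum_jF_j\int_0^{h_j}\phi+\varepsilon+\varepsilon^2\|\phi'\|_\infty. \tag{3.1}$$

*Proof.* Let $n=\lceil C_2K/\varepsilon\rceil$, with $C_2$ chosen below. By Hardy's inequality and the pigeonhole principle, some $\delta=2^{-k}$ with $n+2\le k\le2n+2$ satisfies

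$$\int_{\delta/2<s<4\delta}\big(|\nabla u|^2+\delta^{-2}|v|^2\big)\le CJ^2/n .$$

Cover $\{\delta<s<2\delta\}$ by $O(1/\delta)$ discs $B$ of radius comparable to $\delta$. We require the doubled discs to lie in $\{\delta/2<s<4\delta\}$ and to have bounded overlap.

By (2.3), $\Delta\omega=\operatorname{div}(\omega u+f^\perp)$. The interior $W^{1,3/2}$ estimate, the bound $\|\omega u\|_{3/2}\le\|\omega\|_2\|u\|_6$, Sobolev's inequality and (2.3) give

$$\frac1\delta\int_B|\nabla\Phi|\le C\int_{2B}\big(|\nabla u|^2+\delta^{-2}|u|^2\big)+C\|f\|_{L^2(2B)}+\frac C\delta\|\omega\|_{L^2(2B)} .$$

Let $J^2h_j$ be the mean of $\Phi$ over $\Gamma_j\times(\delta,2\delta)$. Sum over the discs and use $W^{1,1}\subset L^\infty$ on each curve. This gives

$$\frac1\delta\int_\delta^{2\delta}\sup_{\Gamma_j^s}|\Phi-J^2h_j|\,ds\le C\mathcal E,\qquad \mathcal E:=\frac{J^2}n+\frac{KJ}{\delta^2}. \tag{3.2}$$

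Choosing $C_2$ and then $C_1$ large makes $K\mathcal E$ as small a multiple of $\varepsilon J^2$ as we wish. In particular we can choose $s_j\in(3\delta/2,2\delta)$ as required.

Let $\eta_j$ be the cutoff in the $j$-th collar which is $1$ for $s\le\delta$, $0$ for $s\ge3\delta/2$, and linear in between. Write $\chi=\chi_\phi$ and insert $\varphi=\chi u-\sum_j\phi(h_j)\eta_jA\in\mathcal W$ into (2.2).

First consider the part $\chi u$. Since $\chi$ is locally constant near $\partial\Omega$ and constant on $C_R$, we have $\int\nabla^\perp\omega\cdot\nabla\chi=0$. Hence (2.3) gives

$$\int\omega\operatorname{rot}(\chi u)=\int\chi\omega^2+J^2\int_{\Omega'}\phi'(H)|\nabla H|^2-\int f\cdot\nabla\chi .$$

With $\Theta(t)=\int_0^t\tau\phi'(\tau)\,d\tau$, and since $H=0$ on $C_R$,

$$\int\Phi\operatorname{div}(\chi u)=J^2\int_{\Omega'}u\cdot\nabla\Theta(H)=-J^2\sum_jF_j\Theta(h_j).$$

Next consider the parts $\eta_jA$. We have $\int A\cdot\nabla\eta_j=-F_j$ and $\|A\|_{L^1(\Gamma_j^s)}\le CK$. So (3.2) gives

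$$-\int\Phi\operatorname{div}(\eta_jA)=J^2h_jF_j+O(K\mathcal E).$$

The remaining terms are also $O(K\mathcal E)$. Indeed, $u^\perp\cdot A=v^\perp\cdot A$ and $\|v\|_{L^4(s<2\delta)}\le C\delta^{1/2}J$, so

$$\Big|\int\eta_j\omega u^\perp\cdot A\Big|\le C\delta^{1/2}KJ^2,\qquad \Big|\int\omega\operatorname{rot}(\eta_jA)\Big|+\Big|\int f\cdot\varphi\Big|\le\frac{CKJ}\delta .$$

Finally, $h\phi(h)-\Theta(h)=\int_0^h\phi$. Divide by $J^2$ and apply Young's inequality to $\int f\cdot\nabla\chi$, using $K/J^2\le\varepsilon$. ∎

*Proof of Proposition 2.* Let $M$ be a large integer. Put $t_k=2^{-k}/(4\mathcal F)$ and $\varepsilon=t_{M+2N}/2$. We assume $J\ge e^{C_1K/\varepsilon}$ and derive a contradiction.

**Step 1: a function of small energy.** Put $\Gamma_0=C_R$ and $h_0=0$. Let $h^*$ and $h_*$ be the largest and smallest of $h_0,\dots,h_N$. Taking $\phi\equiv1$ in (3.1) gives $h^*-h_*\ge1/(2\mathcal F)$.

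Among the intervals $(h^*-2t_k,h^*-t_k)$, $1\le k\le M+2N$, at least $M$ meet none of the sets $[h_j-\varepsilon,h_j+\varepsilon]$, $j\ge1$. For such an interval, let $\phi$ rise linearly from $0$ to $1$ across it. The right side of (3.1) is at most $3\mathcal Ft_k$, so $\int|\nabla\chi_\phi|^2\le6\mathcal F$.

Let $\phi_*$ be the average of $M$ such ramps, and put $\zeta=\chi_{\phi_*}$. The gradients live on disjoint sets, so

$$\int|\nabla\zeta|^2\le\mu:=6\mathcal F/M .$$

Moreover $\zeta=\phi_*(h_j)$ on $\Gamma_j$, $\phi_*(h^*)=1$, and $\phi_*(t)=0$ for $t\le h_*+1/(4\mathcal F)$.

By the Poincaré and trace inequalities in $\Omega_2$ and Fubini's theorem, there is $r_0\in(1,2)$ such that the oscillation of $\zeta$ on $\partial\Omega\cup C_{r_0}$ is at most $C\sqrt\mu$. We require this to be less than $1/4$. Then $h^*$ and $h_*$ cannot both be attained at indices $j\ge1$, so one of them is $0$.

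If $h^*=0$, then $\zeta<1/4$ on $C_{r_0}$. Hence $\Phi<0$ there, contradicting Lemma 1(c). Therefore $h_*=0$, and

$$\zeta>3/4\ \text{ on }C_{r_0},\qquad \zeta=0\ \text{ on }C_R .$$

**Step 2: the far vorticity has one sign.** Choose $\rho\in(r_0,R)$ with $\bar\zeta(\rho)=1/2$, and let $Q\ge16$. For $r\ge\rho$ we have $|\bar\zeta(r)-1/2|\le C\sqrt{\mu\log(r/\rho)}$.

If $\mu\log Q$ is small, it follows that $Q\rho<R$. It also follows that $1/4<\zeta<3/4$ on two circles of radii $\rho_1\in(\rho,2\rho)$ and $\rho_2\in(Q\rho/2,Q\rho)$.

By Lemma 1(b), $\omega$ has no zero on $C_{\rho_1}$, nor on circles just inside $C_R$. By Lemma 1(a), it has one sign in $\rho_1<|x|<R$. The circulation on $C_R$ is zero, so

$$\int_{\rho_1<|x|<R}|\omega|\le\int_{\Omega_{\rho_1}}|\omega|+CK\le C\rho J .$$

By interpolation, $\|\omega\|_{L^{4/3}(\rho_1<|x|<R)}\le C\rho^{1/2}J$.

**Step 3: contradiction.** Since $\zeta>0$ on $C_{\rho_2}$, we have $b:=\bar H(\rho_2)\ge1/(4\mathcal F)$.

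By (2.1), $\bar p(R)=-\frac12\overline{u_r^2}(R)\ge-CJ^2$. By (1.3), $\bar p(\rho_2)\ge-CJ^2$, and hence $|\bar u(\rho_2)|\le CJ(1+\sqrt b)$. So on the part of $\Omega_R$ where $2^k\rho_2<|x|<2^{k+1}\rho_2$,

$$\|u\|_{L^4}\le C(2^k\rho_2)^{1/2}J(1+k+\sqrt b).$$

By (2.3), $\bar\Phi'=\overline{\omega u_\theta}$. Hölder's inequality on these annuli gives

$$bJ^2=-\frac1{2\pi}\int_{\rho_2<|x|<R}\frac{\omega u_\theta}{|x|}\le CQ^{-1/2}(1+\sqrt b)J^2 .$$

But $b/(1+\sqrt b)\ge1/(8\mathcal F)$. This is a contradiction for $Q=C_3\mathcal F^2$ with $C_3$ large.

All requirements on $\mu$ hold for $M=\lceil C_4\mathcal F\log\mathcal F\rceil$ with $C_4$ large. Then $1/\varepsilon\le\mathcal F^{C\mathcal F}$. ∎

If $N=0$, test (2.2) with $u$. By (1.4) and (2.1), $|\bar u(1)|\le C(1+J)$. Hence $J^2=\int f\cdot u\le CK(1+J)$. So in this case too, $J$ and the local $H^1$ norms are bounded independently of $R$.

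*Proof of Theorem A.* For $0\le t\le1$ define $T_t:\mathcal V\to\mathcal V$ by

$$\int\operatorname{rot}(T_tv)\operatorname{rot}\varphi=\int\big(tf\cdot\varphi-t\operatorname{rot}A\operatorname{rot}\varphi-(\operatorname{rot}u)u^\perp\cdot\varphi\big)\qquad(\varphi\in\mathcal V),$$

where $u=tA+v$. This is a compact homotopy, because $\mathcal V$ embeds compactly in $L^4$. Its fixed points give $R$-solutions for the data $(ta,tf)$, so they are uniformly bounded.

If $v=\tau T_0v$ with $0\le\tau\le1$, testing with $v$ gives $v=0$. Hence the Leray–Schauder degree of $I-T_1$ on a large ball is $1$, and an $R$-solution exists.

Let $R\to\infty$. A subsequence converges weakly in $H^1_{\rm loc}(\overline\Omega)$ and strongly in $L^4_{\rm loc}$. The limit is a D-solution with the stated bound. ∎

## 4. Symmetric flows

Under the hypothesis of Theorem B, average $A$ over the closed group generated by $S$, and run the degree argument in the invariant subspace of $\mathcal V$. By averaging, an invariant functional that vanishes on this subspace vanishes on $\mathcal V$. We obtain invariant $R$-solutions and an invariant limiting D-solution.

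The limit of this solution at infinity is fixed by $S$. If $S$ is a rotation, the limit is zero and we are done.

From now on $S(x_1,x_2)=(x_1,-x_2)$, and $u$ is a symmetric $R$-solution. All constants are independent of $R$. The vorticity is odd in $x_2$, and $\bar u(r)=U(r)e_1$. Put

$$\Pi(r,s)=\{r<|x|<s,\ x_2>0\},\qquad C_r^+=C_r\cap\{x_2\ge0\},$$

$$E(r)=r^{-1}+\|\nabla u\|_{L^2(r/4<|x|<4r)}\qquad(8\le r\le R/4).$$

For each $\varepsilon>0$, the set $\{E>\varepsilon\}$ meets only a bounded number of dyadic intervals $[2^j,2^{j+1}]$.

For $8\le|x|\le R/4$ we have

$$|u|+|\nabla u|+|\nabla^2u|\le C,\qquad |u(x)-U(|x|)e_1|\le C\sqrt{E(|x|)}. \tag{4.1}$$

To see this, note that $|U|\le C$ by (2.1) and (1.4). Apply (1.4) around $x$, with radii $1$ and $|x|/2$. Together with Poincaré's inequality, it shows that the mean of $u$ on $\partial B_1(x)$ is within $C\sqrt E$ of $U(|x|)e_1$. Interior regularity gives the first bound. Interpolating between the Lipschitz bound and Poincaré's inequality on $B_1(x)$ gives the second.

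On $\Pi(1,R)$ define $\psi$ by $\nabla\psi=u^\perp$, with $\psi=0$ on the positive axis. Then

$$\Delta\psi=-\omega,\qquad u\cdot\nabla\psi=0,\qquad \partial_r\psi=0\text{ on }C_R^+ .$$

Sobolev's inequality on dyadic annuli gives $|\psi|\le C|x|$. The function $\psi_0=\psi-F\theta/(2\pi)$ vanishes on both half-axes. We also use the standard identity for solenoidal fields

$$U(r)-U(s)=\frac1\pi\int_{\Pi(r,s)}\frac{\omega\sin\theta}{|x|}. \tag{4.2}$$

On $\Pi(\rho,R)$ define

$$\mathcal B(y,\varphi)=\int(\nabla y-yu)\cdot\nabla\varphi,\qquad \mathcal L=\Delta+u\cdot\nabla .$$

If $\varphi\in H^2$ and $y\,\partial_{\mathbf n}\varphi=0$ on the boundary, then $\mathcal B(y,\varphi)=-\int y\mathcal L\varphi$.

Call $\varphi\in H^1$ *admissible* if it vanishes on the axis and on $C_\rho^+$. No condition is imposed on $C_R^+$. Since $\nabla\omega-\omega u=-\nabla^\perp\Phi$ and $\Phi=0$ on $C_R$,

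$$\mathcal B(\omega,\varphi)=0\quad\text{for admissible }\varphi. \tag{4.3}$$

We need **Kato's inequality** in the following form. Let $y\in H^1$ vanish on the axis, and let $\nu$ be a nonnegative multiple of arc length on a half-circle. Suppose $\mathcal B(y,\varphi)\le\int\varphi\,d\nu$ for all admissible $\varphi\ge0$. Then $\mathcal B(y^+,\varphi)\le\int\varphi\,d\nu$ for every bounded $\varphi\ge0$ in $H^1$ with $y\varphi=0$ on $C_\rho^+$. To prove it, test with $\varphi\min(y^+/t,1)$ and let $t\downarrow0$.

**Lemma 4.** *Let $8\le r\le R/4$.*

(a) *The integral $I(r)=\int_{\Pi(r,R)}\omega u_\theta/|x|$ satisfies $|I(r)|\le CE(r)$.*

(b) *For each $c>0$ there is $c'>0$ such that $|U(r)|\ge c$ and $E(r)\le c'$ imply $\int_{\Pi(r,R)}\omega^2\ge c'$.*

*Proof.* (a) Let $\chi$ be a smooth radial cutoff, equal to $0$ on $B_r$ and to $1$ outside $B_{2r}$. By Kato's inequality, $\mathcal B(\omega^\pm,\cdot)$ is nonpositive on $\chi\theta$ and on $\chi(\pi-\theta)$. Hence

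$$|\mathcal B(\omega^\pm,\chi\theta)|\le\pi|\mathcal B(\omega^\pm,\chi)|=\pi\Big|\int\omega^\pm\mathcal L\chi\Big|\le CE(r).$$

On the other hand, $\mathcal B(\omega,\chi\theta)=-\int\omega\mathcal L(\chi\theta)=-I(r)+O(E(r))$.

(b) Choose $s\in(r,2r)$ with $\int_0^{2\pi}|\partial_\theta u(s,\theta)|^2d\theta\le CE(r)^2$. The computation behind (2.1) gives

$$\int_{s<|x|<R}|\nabla u|^2+2\pi U(R)^2\le2\int_{\Pi(r,R)}\omega^2+CE(r)^2 .$$

If the right side is small, then $U(r)$ is small by (1.4). ∎

## 5. The drift selects the sign of the vorticity

Given $c>0$, call $(\rho,\ell)$ a *$c$-neck* if $16\le\rho<\ell\le R/8$ and

$$U\ge c,\qquad E\le E_c\qquad\text{on }[\rho/2,2\ell].$$

Here $E_c>0$ is a small constant, fixed in the next proof, which depends only on $c$ and the data.

For a neck, let $w$ solve $\Delta w=u\cdot\nabla w$ in $\Pi(\rho,\ell)$, with $w=\omega$ on $C_\rho^+$ and $w=0$ on the rest of the boundary. Its odd extension solves a Dirichlet problem in a full annulus. By the maximum principle, (4.1) and Schauder estimates, $\|w\|_{C^2}\le C$.

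Extend $w$ by zero to $\Pi(\rho,R)$ and put $z=\omega-w$. By (4.3),

$$\mathcal B(z,\varphi)=-\int_{C_\ell^+}\varphi\,\partial_rw\qquad\text{for admissible }\varphi, \tag{5.1}$$

where the derivative is taken from inside.

**Lemma 5.** *For every $n\ge1$ there is $\kappa\in(0,1/100)$ with the following property. If $(\rho,\ell)$ is a $c$-neck with $\rho=\ell^\kappa$, and $\ell$ is large depending on $n$ and $c$, then*

$$\text{(i)}\ \int|zw|\le\ell^{-1/10},\qquad \text{(ii)}\ \max_{C_\rho^+}\omega\ge\ell^{-3},\qquad \text{(iii)}\ \partial_rw\le\ell^{-n}\ \text{ on }C_\ell^+ .$$

*Proof.* Put $M=24n+12$. For open $G\subset(0,\infty)$ let

$$\Lambda(G)=\min\Big\{M,\ \inf_{0\ne V\in C_c^\infty(G)}\frac{\int(V'^2+\beta^2V^2)\,d\beta}{\int V^2\,d\beta}\Big\}.$$

The Dirichlet harmonic oscillator on $(0,\infty)$ has the simple lowest eigenvalue $3$, with positive eigenfunction $\beta e^{-\beta^2/2}$. So $\Lambda\ge3$. Moreover there is $\delta\in(0,1)$ such that

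$$G\cap G'=\emptyset,\quad\Lambda(G)<3+\delta\quad\Longrightarrow\quad\Lambda(G')=M. \tag{5.2}$$

Indeed, the form domain embeds compactly in $L^2$. If (5.2) failed for every $\delta$, disjointly supported normalized functions would converge to the ground state and to a nonzero function. The product of these limits would be zero, which is impossible.

Put $\eta=\min(\delta/8,1/100)$ and $\kappa=\eta/(4M+8)$. Below, $o(1)$ refers to $\ell\to\infty$. None of the smallness conditions on $E_c$ will involve $n$.

**Step 1: parabolic coordinates.** Let $\tilde U(r)=(\log2)^{-1}\int_r^{2r}U(s)\,ds/s$. Then $|\tilde U-U|+r|\tilde U'|\le CE$. On $\Pi(\rho,\ell)$ put

$$Z=\rho^2+\tilde U(|x|)x_1+iY,\qquad Y=\psi+|F|+1 .$$

By (4.1), $DZ=U(|x|)\,\mathrm{Id}+O(\sqrt E)$. Integrating in $\theta$ from the nearer half-axis gives $\psi_0=(U+O(\sqrt E))x_2$. So for small $E_c$,

$$u_1\ge c/2,\qquad Y\ge\psi_0+1\ge1,\qquad |Z-\rho^2|\asymp|x| .$$

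Two points with the same image therefore lie in a half-annulus whose radii have bounded ratio. There $DZ$ is close to a fixed positive multiple of the identity, and the points can be joined by a path of length comparable to their distance. Hence $Z$ is injective if $E_c$ is small.

Write $\sqrt Z=\alpha+i\beta$ with $\alpha,\beta>0$. Then

- $dx\asymp|Z|\,d\alpha\,d\beta$, and $|x|/(C\rho^2)\le|Z|\le C\rho|x|$;
- $\alpha\le C\sqrt\ell$, and $|Z|\asymp|x|$ wherever $|Z|\ge2\rho^2$;
- $\alpha\le2\rho$ and $\beta\le C$ on $\Pi(\rho,2\rho)$.

We have $u\cdot\nabla w\,dx=dw\wedge dY$ and $Y=2\alpha\beta$. So in the variables $(\alpha,\beta)$ the equation for $w$ becomes

$$\operatorname{div}(\mathsf a\nabla w)=2\alpha\,\partial_\alpha w-2\beta\,\partial_\beta w .$$

The matrix $\mathsf a$ is symmetric, and $|\mathsf a-\mathrm{Id}|\le\epsilon:=C\sqrt{E(|x|)}\le1/2$.

**Step 2: a weighted estimate.** Put

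$$\Lambda^\pm(\alpha)=\Lambda(\{\beta:\pm w(\alpha,\beta)>0\}),\qquad P^\pm(t)=\exp\int_1^{\max(t,1)}\Lambda^\pm(\alpha)\frac{d\alpha}\alpha .$$

The functions $\Lambda^\pm$ are upper semicontinuous, hence measurable. We claim that

$$\int(w^\pm)^2\,e^{\beta^2/2}\,P^\pm\big(\sqrt{|x|}\big)\,\frac{dx}{|x|}\le\ell^\eta. \tag{5.3}$$

Let $\chi$ be a smooth radial cutoff, equal to $0$ on $B_\rho$ and to $1$ outside $B_{2\rho}$. Let $\xi(\alpha)$ be Lipschitz and zero for $\alpha\le2\rho$. Put $\phi=\beta^2/2+\xi(\alpha)$ and $V=\chi e^\phi w^\pm$. Testing the equation with $\pm\chi^2e^{2\phi}w^\pm$ gives

$$\iint\Big[\mathsf a\nabla V\cdot\nabla V-\big(\mathsf a\nabla\phi\cdot\nabla\phi+2\alpha\xi'-2\beta^2\big)V^2\Big]\le C\rho .$$

The right side bounds the terms containing $\nabla\chi$, estimated in the $x$ variables. Consequently

$$\iint\Big[(1-\epsilon)(V_\beta^2+\beta^2V^2)-(2\alpha\xi'+2\xi'^2)V^2\Big]\le C\rho. \tag{5.4}$$

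For $\alpha>2\rho$ and $\beta\le\alpha$ we have $|x|\asymp\alpha^2$. Let $\epsilon_*(\alpha)\le1/2$ be the supremum of $\epsilon$ over this range of radii in the neck. The Dirichlet bound gives $\int\epsilon_*^4\,d\alpha/\alpha\le C$.

On a slice $\alpha>2\rho$, take a partition $\chi_1^2+\chi_2^2=1$ subordinate to $\{\beta<\alpha\}$ and $\{\beta>\alpha/2\}$, with $|\chi_i'|\le C/\alpha$. We have $\sum_i(\chi_iV)_\beta^2=V_\beta^2+V^2\sum_i\chi_i'^2$, and $\alpha^2/8\ge M$ for large $\ell$. Hence

$$\int(1-\epsilon)(V_\beta^2+\beta^2V^2)\,d\beta\ge\big((1-\epsilon_*)\Lambda^\pm-C\alpha^{-2}\big)\int V^2d\beta .$$

On slices $\alpha\le2\rho$, the left side is at least $\frac32\int V^2d\beta$.

Now choose $2\alpha\xi'=(1-\epsilon_*)\Lambda^\pm-\eta/2$ for $\alpha>2\rho$. Then (5.4) gives $\iint V^2\le C\rho/\eta$. By Hölder's inequality for $\epsilon_*$,

$$\log P^\pm(\alpha)-2\xi(\alpha)\le M\log(2\rho)+CM(\log\ell)^{3/4}+\frac\eta2\log(C\sqrt\ell)\le\frac\eta2\log\ell .$$

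Also $P^\pm(\sqrt{|x|})\le C\rho^M(1+\beta)^MP^\pm(\alpha)$, and $w$ is bounded on $\Pi(\rho,2\rho)$. So the left side of (5.3) is at most $C\rho^{M+2}\ell^{\eta/2}=C\ell^{3\eta/4}$. This proves (5.3).

Since $\Lambda^\pm\ge3$, we have in particular

$$\int w^2|x|^{1/2}\le2\ell^\eta,\qquad \int z^2\le C\ell^\eta. \tag{5.5}$$

**Step 3: proof of (i).** In the neck, $z$ solves the homogeneous equation and vanishes on $C_\rho^+$ and on the axis. Let $\chi_0$ be a smooth radial cutoff, equal to $1$ on $B_{\ell/2}$ and compactly supported in $B_\ell$. For $2\rho\le r\le\ell/2$ put $m=\chi_0^2\,(2-\tanh(x_1/r))$. Then

$$\int z^2\mathcal Lm=2\int m|\nabla z|^2\ge0 .$$

Since $u_1\ge c/2$ and $r$ is large, $\mathcal Lm\le-(Cr)^{-1}1_{B_r}+C/\ell$. Therefore

$$\int_{\Pi(\rho,r)}z^2\le Cr\ell^{\eta-1}. \tag{5.6}$$

Split $\int|zw|$ at $|x|=\sqrt\ell$. Then (5.5) and (5.6) bound it by $C\ell^{\eta-1/8}$, which proves (i).

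**Step 4: the outgoing moment is positive.** Insert $\varphi=\chi\psi_0$ in (5.1). We have $\mathcal L\psi_0=-\omega-\frac F{2\pi}u_\theta/|x|$. The contribution of $\Pi(\rho,2\rho)$ is $o(1)$ by (5.6). Thus

$$-\int_{C_\ell^+}\psi_0\,\partial_rw=\int z\omega+\frac F{2\pi}\int\frac{zu_\theta}{|x|}+o(1).$$

Recall that $z=\omega$ outside $B_\ell$. If $E_c\le c'$, then Lemma 4(b) and (i) give

$$\int z\omega=\int z^2+\int zw\ge c'-o(1).$$

By (5.5) and (5.6), $\int zu_\theta/|x|=I(\sqrt\ell)+o(1)$. Lemma 4(a) gives $|I(\sqrt\ell)|\le CE_c$. So for small $E_c$,

$$\int_{C_\ell^+}Y\,(-\partial_rw)^+\ge-\int_{C_\ell^+}\psi_0\,\partial_rw\ge c'/2 .$$

Extend $w^+$ by zero across the axis and across $C_\ell$. By Kato's inequality, $(\Delta-u\cdot\nabla)w^+$ is a nonnegative measure in $\rho<|x|<R$. It dominates $(-\partial_rw)^+ds$ on $C_\ell^+$. Testing it with $(1-\chi_0)Y$ gives

$$c'/2\le C\int_{\Pi(\ell/2,\ell)}w^+\big(|\omega|+Y/\ell\big). \tag{5.7}$$

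The right side is at most $C\ell^2\max w^+$. The maximum principle now gives (ii).

**Step 5: proof of (iii).** The term with $|\omega|$ in (5.7) is $o(1)$ by (5.5). Since $Y=2\alpha\beta$,

$$\int_{\Pi(\ell/2,\ell)}(Y/\ell)^2e^{-\beta^2/2}\,dx\le C\sqrt\ell .$$

The Cauchy–Schwarz inequality in (5.7), together with (5.3), gives $P^+(\sqrt\ell)\le C\ell^{3/2+\eta}$. Hence

$$\int_1^{\sqrt\ell}(\Lambda^+-3)\frac{d\alpha}\alpha\le2\eta\log\ell\le\frac\delta4\log\ell .$$

So $\Lambda^+<3+\delta$ on a subset of $[1,\sqrt\ell]$ of logarithmic measure at least $\frac14\log\ell$. On that subset $\Lambda^-=M$, by (5.2). Thus $P^-(\sqrt\ell)\ge\ell^{M/4}$, and (5.3) gives

$$\int_{\Pi(\ell/2,\ell)}(w^-)^2\le C\ell^{2-M/4}=C\ell^{-6n-1}.$$

If $\partial_rw=t>0$ at a point of $C_\ell^+$, the $C^2$ bound makes this integral at least $t^6/C$. This proves (iii). ∎

**Lemma 6.** *For $c>0$ and $m\ge2$ there are $b\in(0,1)$ and $r_0$ with the following property. If $r_0\le r\le R/8$ and $U\ge c$ on $[r^b,2r]$, then*

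$$\|\omega^-\|_{L^2(\Pi(r,R))}\le r^{-b}\qquad\text{if }R\le r^{10m},$$

$$\|\omega^-\|_{L^2(\Pi(r,r^m))}\le r^{-m}\qquad\text{if }R>r^{10m}.$$

*Proof.* Suppose $\{E>E_c\}$ meets at most $k$ dyadic intervals. Put $b_0=1$, and for $0\le i\le k$ define

$$n_i=1+20m/b_i,\qquad\kappa_i=\kappa(n_i),\qquad b_{i+1}=b_i\kappa_i/2 .$$

Let $b=b_{k+1}$. For large $r$, the $k+1$ ranges $[r^{b_i\kappa_i}/2,\,2r^{b_i}]$ lie in $[r^b,2r]$, and no dyadic interval meets two of them. So for some $i$, with $\ell=r^{b_i}$, the pair $(\ell^{\kappa_i},\ell)$ is a $c$-neck. Apply Lemma 5 to it with $n=n_i$, and note that $\ell^{1-n}=r^{-20m}$.

Put $y=z^-$, which equals $\omega^-$ outside $B_\ell$. By (5.1), (iii) and Kato's inequality, $\mathcal B(y,\varphi)\le\ell^{-n}\int_{C_\ell^+}\varphi$ for every bounded $\varphi\ge0$ in $H^1$. Adding a constant to $\varphi$ does not change $\mathcal B(y,\varphi)$. Hence

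$$\mathcal B(y,\varphi)\le2\pi r^{-20m}\|\varphi\|_\infty\qquad\text{for all }\varphi\in H^1\cap L^\infty. \tag{5.8}$$

Suppose $R\le r^{10m}$, and take $\varphi=-\psi$. Then $\mathcal B(y,-\psi)=-\int y\omega=\int y^2-\int yw$. By (i) and (5.8), $\int y^2\le\ell^{-1/10}+Cr^{-10m}\le r^{-2b}$.

Suppose $R>r^{10m}$. Choose $s\in(r^{9m},2r^{9m})$ such that the integral of $\omega^2$ over $s-1<|x|<s+1$ is at most $C/s$. Since $\omega$ is uniformly Lipschitz there, $t:=\max_{C_s}|\omega|\le Cs^{-1/4}$.

Take $\varphi=(y-t)^+1_{B_s}$. The drift term integrates to zero, so (5.8) gives $\int|\nabla\varphi|^2\le Cr^{-20m}$. Since $\varphi$ vanishes on the axis, Poincaré's inequality yields

$$\|y\|_{L^2(\Pi(r,r^m))}\le Cr^m(t+r^{-10m})\le r^{-m}.\qquad∎$$

## 6. The Biot–Savart argument and the proof of Theorem B

Positive vorticity in a half-plane propels itself along the boundary, so it can be steady only against an opposing stream. The next lemma makes this quantitative. Put $\|y\|_*=\sum_j\|y\|_{L^2(2^j<|x|<2^{j+1})}$.

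**Lemma 7.** *For each $\lambda>0$ there is $\sigma>0$ with the following property. Suppose $8\le s_1\le R/4$, $s_1<s_2\le R$, and*

$$U(s_1)\ge3\lambda/4,\qquad E(s_1)\le\sigma,\qquad\|\omega^-1_{\Pi(s_1,s_2)}\|_*\le\sigma .$$

(a) *If $s_2\le R/4$, $E(s_2)\le\sigma$, and $U$ takes the value $\lambda/2$ in $[s_1,s_2]$, then $U(s_2)\le-\sigma$.*

(b) *The case $s_2=R$ cannot occur.*

*Proof.* (a) Define $\Psi$ on the upper half-plane as

- $U(s_1)x_2$ for $|x|\le s_1/2$;
- $\psi_0$ on $\Pi(s_1,s_2)$;
- $U(s_2)x_2$ for $|x|\ge2s_2$.

Interpolate by smooth radial cutoffs, and let $\varpi=-\Delta\Psi$. By Poincaré's inequality, $\varpi$ has $L^2$ norm at most $C\sigma$ on the two transition regions. Thus $\|\varpi\|_2\le C$ and $\|\varpi^-\|_*\le C\sigma$. By (4.2),

$$\pi\lambda/4\le\mathfrak m:=\int\frac{\varpi^+\sin\theta}{|x|}\le C .$$

Since $\partial_r\psi_0=-u_\theta$, Lemma 4(a) gives

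$$\int\frac{\varpi\,\partial_r\Psi}{|x|}=I(s_2)-I(s_1)+O(\sigma)=O(\sigma). \tag{6.1}$$

Let $x$ and $y$ have polar angles $\theta$ and $\theta'$. Put $t=\log(|x|/|y|)$ and $D_\pm=\cosh t-\cos(\theta\pm\theta')$. The Green function of the half-plane is $G=\frac1{4\pi}\log(D_+/D_-)$, and

$$q(t):=-\partial_tG=\frac{\sin\theta\sin\theta'\sinh t}{2\pi D_+D_-}.$$

We have $\Psi=U(s_2)x_2+\int G(\cdot,y)\varpi(y)\,dy$. Insert this in (6.1) and symmetrize in $x$ and $y$:

$$U(s_2)\,\mathfrak m+\frac12\iint k(x,y)\varpi(x)\varpi(y)=O(\sigma), \tag{6.2}$$

where

$$k=q(t)\big(|y|^{-2}-|x|^{-2}\big)=\frac{\sin\theta\sin\theta'\,\sinh^2t}{\pi|x||y|\,D_+D_-}.$$

We have $\cosh t-1\le D_-\le D_+\le\cosh t+1$ and $D_+-D_-=2\sin\theta\sin\theta'$. These give

$$\frac{\sin\theta\sin\theta'}{\pi|x||y|}\tanh^2\frac t2\le k\le\frac1{\pi|x||y|},\qquad k\le\frac{C\sin\theta\sin\theta'}{|x||y|}\ \text{ if }|t|\ge1 .$$

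By the upper bounds,

$$\iint k\,\varpi^+(x)\varpi^-(y)\le C(\|\varpi\|_2+\mathfrak m)\int\frac{\varpi^-}{|y|}\le C\sigma .$$

By the Cauchy–Schwarz inequality, the measure $\varpi^+\sin\theta\,dx/|x|$ gives mass at most $C\sqrt h$ to any band $\{|\log|x|-t_0|<h\}$. Choose $h$ with $C\sqrt h=\pi\lambda/8$. The lower bound on $k$ gives

$$\iint k\,\varpi^+(x)\varpi^+(y)\ge\frac{\mathfrak m^2}{2\pi}\tanh^2\frac h2\ge c_1>0,$$

with $c_1$ independent of $\sigma$. So (6.2) gives $U(s_2)\mathfrak m\le-c_1/2+C\sigma$. This proves (a) for small $\sigma$.

(b) Modify $\psi_0$ only at the inner end. Then $\Psi$ vanishes on the axis and $\partial_r\Psi=0$ on $C_R^+$. With $y^*=R^2y/|y|^2$,

$$\Psi(x)=\int\big(G(x,y)+G(x,y^*)\big)\varpi(y)\,dy .$$

Hence $3\lambda/4\le\partial_2\Psi(0)\le2\mathfrak m/\pi$. Also $\mathfrak m\le C$ by (4.2).

Identity (6.1) holds with $I(R)=0$. It becomes $\iint(k+k^*)\varpi(x)\varpi(y)=O(\sigma)$, where

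$$k^*=q(t^*)\big(|x|^{-2}+|y|^{-2}\big)\ge0,\qquad t^*=\log\frac{R^2}{|x||y|}.$$

For $t^*\ge1$ we have $k^*\le C\sin\theta\sin\theta'/(|x||y|)$. For $t^*\le1$ we have $k^*\le C/(R|x-y|)$, and this kernel has operator norm at most $C$ on $L^2(B_R)$ by Schur's test. So the mixed terms are again $O(\sigma)$. We obtain $c_1\le C\sigma$, which is false for small $\sigma$. ∎

*Proof of Theorem B.* Take symmetric $R$-solutions converging to a D-solution along a sequence $R\to\infty$. The convergence is locally smooth in $|x|>1$. The D-solution tends to $\lambda e_1$ at infinity for some $\lambda$. We suppose $\lambda\ne0$.

The mirror flow $(-u_1,u_2)(-x_1,x_2)$ is an $R$-solution for the mirrored data and satisfies the same bounds. It has mean $-U$ and vorticity $-\omega(-x_1,x_2)$. So we may assume $\lambda>0$.

We fix constants in the following order.

1. Take $\sigma$ from Lemma 7.
2. Take $E_\sigma$ and $\kappa$ from Lemma 5, with $c=\sigma$ and $n=1$.
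3. Let $k$ bound the number of dyadic intervals met by $\{E>\min(\sigma,E_\sigma)\}$, and put $m=10(2/\kappa)^{k+1}$.
4. Take $b$ and $r_0$ from Lemma 6, with $c=\lambda/2$ and this $m$.
5. Choose $r_1\ge8$ such that the limit flow has $U>7\lambda/8$ on $[r_1,\infty)$.
6. Choose $s_1\ge\max(r_0,r_1^{1/b})$ so large that the limit flow has $E(s_1)<\sigma$, and $\sum_{j\ge0}(2^js_1)^{-b}\le\sigma/4$.

For large $R$ in the sequence, $U(s_1)\ge3\lambda/4$ and $E(s_1)\le\sigma$. Let $L\le R/4$ be maximal with $U\ge\lambda/2$ on $[r_1,L]$. Local convergence gives $L\to\infty$.

Lemma 6 applies to every $r\in[s_1,L/2]$. In both of its cases, $\|\omega^-\|_{L^2(\Pi(r,2r))}\le r^{-b}$. Hence

$$\|\omega^-1_{\Pi(s_1,L/2)}\|_*\le\sigma/2. \tag{6.3}$$

Now apply Lemma 6 with $r=L/2$.

**Case 1: $R\le(L/2)^{10m}$.** Then $\|\omega^-1_{\Pi(L/2,R)}\|_*\le CL^{-b}\log L\le\sigma/2$ for large $L$. Together with (6.3), this contradicts Lemma 7(b).

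**Case 2: $R>(L/2)^{10m}$.** Then $U(L)=\lambda/2$, and

$$\|\omega^-\|_{L^2(\Pi(L/2,\,(L/2)^m))}\le(L/2)^{-m}. \tag{6.4}$$

Consider the radii $\ell=L^{(2/\kappa)^i}$ for $1\le i\le k+1$. All of them are at most $L^{m/10}$. The ranges $[\ell^\kappa/2,2\ell]$ lie in $(L,(L/2)^m)$, and no dyadic interval meets two of them. So on one of them $E\le\min(\sigma,E_\sigma)$.

By (6.3), (6.4) and Lemma 7(a), $U\le-\sigma$ throughout that range. Hence $(\ell^\kappa,\ell)$ is a $\sigma$-neck of the mirror flow. Lemma 5(ii) gives a point of $C^+_{\ell^\kappa}$ where $\omega\le-\ell^{-3}$.

Since $\omega$ is uniformly Lipschitz there, the left side of (6.4) is at least $\ell^{-6}/C\ge L^{-3m/5}/C$. This contradicts (6.4) for large $L$.

Both cases are impossible, so $\lambda=0$. ∎

## References

[A] C. J. Amick, On Leray's problem of steady Navier–Stokes flow past a body in the plane, *Acta Math.* 161 (1988).

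[CMP] C. Conca, F. Murat, O. Pironneau, The Stokes and Navier–Stokes equations with boundary conditions involving the pressure, *Japan. J. Math.* 20 (1994).

[G] G. P. Galdi, Stationary Navier–Stokes problem in a two-dimensional exterior domain, in *Handbook of Differential Equations: Stationary Partial Differential Equations*, Vol. I (2004).

[GH] Z. Guo, M. Hillairet, Extension of Hamel paradox for the 2D exterior Navier–Stokes problem, arXiv:2412.17399.

[GKR] J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier–Stokes flows with compactly supported force, *Comm. Math. Phys.* 397 (2023).

[GuW] J. Guillod, P. Wittwer, Asymptotic behaviour of solutions to the stationary Navier–Stokes equations in two dimensional exterior domains with zero velocity at infinity, arXiv:1307.6807.

[GW] D. Gilbarg, H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier–Stokes equations with bounded Dirichlet integral, *Ann. Scuola Norm. Sup. Pisa* (4) 5 (1978).

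[H] M. Higaki, Existence of planar non-symmetric stationary flows with large flux in an exterior disk, *J. Differential Equations* 360 (2023).

[HW] M. Hillairet, P. Wittwer, On the existence of solutions to the planar exterior Navier–Stokes system, *J. Differential Equations* 255 (2013).

[KPR14] M. Korobkov, K. Pileckas, R. Russo, The existence of a solution with finite Dirichlet integral for the steady Navier–Stokes equations in a plane exterior symmetric domain, *J. Math. Pures Appl.* 101 (2014).

[KPR15] M. Korobkov, K. Pileckas, R. Russo, Solution of Leray's problem for stationary Navier–Stokes equations in plane and axially symmetric spatial domains, *Ann. of Math.* 181 (2015).

[KPR19] M. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary D-solution of steady Navier–Stokes system in 2D exterior domains, *Arch. Ration. Mech. Anal.* 233 (2019).

[KPR20] M. Korobkov, K. Pileckas, R. Russo, On the steady Navier–Stokes equations in 2D exterior domains, *J. Differential Equations* 269 (2020).

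[KPR21] M. Korobkov, K. Pileckas, R. Russo, Leray's plane steady state solutions are nontrivial, *Adv. Math.* 376 (2021).

[L] J. Leray, Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique, *J. Math. Pures Appl.* 12 (1933).

[LP] Z. Li, X. Pan, Existence of the planar stationary flow in the presence of interior sources and sinks in an exterior domain, arXiv:2412.18474.

[PR] K. Pileckas, R. Russo, On the existence of vanishing at infinity symmetric solutions to the plane stationary exterior Navier–Stokes problem, *Math. Ann.* 352 (2012).

[R] A. Russo, A note on the exterior two-dimensional steady-state Navier–Stokes problem, *J. Math. Fluid Mech.* 11 (2009).

[Z] Z. Zhang, Leray's problem for the stationary Navier–Stokes equations with low-regularity data in planar and three-dimensional axisymmetric Lipschitz domains, arXiv:2611.29707.
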